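\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fB}{\mathfrak{B}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fitt}{Fitt}
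\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[The singularities of $\Hilb^n(\CC^3)$]{The singularities of the reduced Hilbert scheme of points in three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The Hilbert scheme $\Hilb^n(\CC^d)$ is smooth and irreducible for $d\leq 2$ \cite{Fog}, and reducible for $d\geq 3$ and $n\gg 0$ \cite{Iar}. This paper concerns its singularities for $d=3$, the first dimension in which they appear. A survey of open problems in the subject is \cite{Jel:open}.

In his work on Haiman's conjecture \cite[Section 5.2]{Hai}, Lee \cite{Lee} raised the question of how bad the singularities of $\Hilb^n(\CC^d)$ can be once $d>2$.\footnote{A gap in the proof of the main theorem of \cite{Lee} is reported in \cite{GM}. We do not use that theorem.} It is now known that the principal component need not be Gorenstein \cite{GM}, and that its isospectral cover need not be normal for any $d\geq 3$ \cite{Erc}. For the whole Hilbert scheme, the natural standard is Murphy's law in the sense of Vakil \cite{Vak}. Erman \cite{Erm} proved it for Hilbert function strata. Jelisiejew \cite{Jel:path} then proved that the Hilbert scheme of points of $\mathbb{A}^{16}$ satisfies it \emph{up to retraction}. He suggested that $16$ might be lowered to $6$ or even $4$, and set the case $d=3$ apart, because the Hilbert scheme is then the critical locus of a function.

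We prove Murphy's law up to retraction for the reduced Hilbert scheme in dimension three. Write $H^n=\Hilb^n(\CC^3)_{\mathrm{red}}$. An analytic germ $(Y,y)$ is a \emph{retract} of a germ $(X,x)$ if there are holomorphic maps $(Y,y)\to(X,x)\to(Y,y)$ whose composition is the identity.

\begin{theoremalpha}\label{main}
Let $Y$ be a reduced scheme of finite type over $\mathbb{Q}$, and let $y\in Y(\CC)$. For every sufficiently large $n$ there is a point $I\in H^n$ such that $(Y_\CC,y)$ is a retract of $(H^n,I)$. If the germ $(Y_\CC,y)$ is irreducible, then it is also a retract of the germ at $I$ of an irreducible component of $H^n$.
\end{theoremalpha}

Thus a property of singularities that passes to retracts fails on $H^n$ for large $n$ as soon as it fails on some reduced scheme of finite type over $\mathbb{Q}$. For instance, taking $Y$ to be a cusp shows that $H^n$ and some of its irreducible components are not seminormal, hence not Du Bois. Up to a smooth factor, every germ of $H^n$ is a germ of the reduced Hilbert scheme of any smooth variety of dimension at least three, and also a germ of the variety of commuting triples of matrices. So Theorem~\ref{main} holds for these spaces too, and by \cite{Fog} the dimension three cannot be lowered.

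The theorem has three limitations. It is proved over $\CC$ and for the reduced structure, whereas \cite{Jel:path} is a statement about schemes over $\mathbb{Z}$. As in \cite{Jel:path}, we do not remove the retraction. Finally, the theorem gives no information on the principal component.

We now describe the proof. The method of \cite{Jel:path} uses ideals whose only tangent vectors of negative degree are translations. We make no tangent space computation on $H^n$. We pass instead through the reduced punctual Hilbert scheme $H^\ell_0\subset H^\ell$ of subschemes supported at the origin.

\begin{thm}\label{transfer}
Let $\cc\in H^\ell_0$ be a complete intersection. Then $(H^\ell_0,\cc)$ is a retract of a germ of $H^n$, for some $n$.
\end{thm}

\begin{thm}\label{punctual}
Let $(Y,y)$ be as in Theorem~\ref{main}. Then $(Y_\CC,y)$ is a retract of $(H^\ell_0,\cc)$, for some $\ell$ and some complete intersection $\cc$.
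\end{thm}

\begin{proof}[Proof of Theorem~\ref{main}]
Theorems~\ref{transfer} and~\ref{punctual} give the first assertion for one value of $n$. Adding reduced points multiplies the germ of $H^n$ by a smooth germ, which gives all larger values. If $(Y_\CC,y)$ is irreducible, then its image lies in one component of $H^n$, and we restrict the retraction to that component.
\end{proof}

For Theorem~\ref{transfer}, we build $\cc$ into the presentation of the canonical module of a much larger algebra, chosen in a family that is extremal for a certain dimension count. A deformation in which $\cc$ did not remain concentrated at one point would produce a family that beats the extremal one. The count rests on Iarrobino's observation \cite{Iar} that families of finite algebras in three variables can grow faster than their length, and on the Buchsbaum--Eisenbud structure theorem \cite{BE:pf}.

For Theorem~\ref{punctual}, we take $\cc=(g_0,f_1,f_2)$, where the surface $g_0=0$ encodes a line arrangement and $f_1,f_2$ vanish to high order. The next two results show that a deformation of $\cc$ in $H^\ell_0$ must preserve the arrangement. Here $p_g$ is the geometric genus of a normal surface singularity.

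\begin{prop}\label{genus}
Let $S_0=\{g_0=0\}\subset(\CC^3,0)$ be an isolated singularity. Let $\widetilde S\to S_0$ be a resolution whose exceptional curve has simple normal crossings, and let $A$ be an exceptional divisor with $-A$ ample. For $\nu\gg0$ there are polynomials $f_1,f_2$ that generate the ideal sheaf $\OO_{\widetilde S}(-\nu A)$ and have the following property. Let $\ell=-(\nu A)^2$ be the colength of $(g_0,f_1,f_2)$ at the origin. If $(g',f_1',f_2')$ has colength $\ell$ at the origin, and its jet of a fixed high order is close enough to that of $(g_0,f_1,f_2)$, then
\[
p_g(\{g'=0\},0)\geq p_g(S_0,0).
\]
\end{prop}

\begin{lem}\label{cone}
Let $S_t\subset\CC^3$ be an algebraic family of surfaces over a smooth curve, such that $S_0$ has an isolated singularity at the origin. For small $t\neq0$,
\[
\sum_{p}p_g(S_t,p)\leq p_g(S_0,0),
\]
where the sum is over the singular points of $S_t$ that tend to the origin.

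Suppose that equality holds. Let $D$ be a reduced irreducible component of the projectivized tangent cone of $S_0$, of geometric genus at least $2$. Then, after a base change, there is a section $p(t)\to0$ of non-rational singular points of $S_t$ whose projectivized tangent cones specialize to a curve containing $D$.
\end{lem}

The proof of Proposition~\ref{genus} adapts Mumford's use of traces of $2$-forms on families of zero-cycles \cite{Mum}. The inequality in Lemma~\ref{cone} is due to Elkik \cite{Elk}. As in \cite{Vak}, the source of arbitrary singularities is Mn\"ev's theorem \cite{Mne,Laf}. The idea of transporting pathologies of plane curves to surface singularities goes back to Luengo \cite{Lue}.

\section{Dimensions of families in the Hilbert scheme of points}\label{families}

In this section we prove the estimates needed for Theorem~\ref{transfer}. Let $R=\CC[x,y,z]$, and let $(\OO,\mm)$ be its completed local ring at the point under discussion. For a module $M$ of finite length, $|M|$ is its length and $M^\vee=\Hom_\CC(M,\CC)$. We identify $I\in H^n$ with the submodule $(R/I)^\vee$ of $R^\vee$. In Sections~\ref{families} and~\ref{retraction} the integer $\ell$ is fixed, and $C$ denotes positive constants that depend only on $\ell$.

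We will use two elementary facts.

\begin{enumerate}
\item[(F1)] If $\mathfrak a$ has colength $b$ in a polynomial ring in $e$ variables, then $\mathfrak a^2$ has colength at most $2^eb$. Indeed, the initial ideal of $\mathfrak a^2$ contains the squares of the monomials in the initial ideal of $\mathfrak a$.
\item[(F2)] The cyclic submodules of colength $b$ in a module of finite length form a set of dimension at most $b$. Equality holds if a general element generates a submodule of colength $b$. Indeed, the generators of a cyclic module $G$ form a set of dimension $|G|$.
\end{enumerate}

\begin{defn}
A \emph{family of length $b$} is an irreducible constructible set $\fP$ of commuting triples of $b\times b$ matrices, stable under conjugation. Its members are regarded as $R$-modules. It is \emph{local} if each member is supported at one point. We put
\[
\delta(\fP)=\dim\fP-b^2,\qquad s(\fP)=\min_{P\in\fP}|\Sym^2_RP^\vee|,
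\]
\[
v(\fP)=\delta(\fP)+s(\fP)-4b.
\]
\end{defn}

These numbers do not change when $\fP$ is replaced by a dense subfamily. They are additive on direct sums with disjoint supports. Hence a general member of any family $\fP$ is a direct sum of members of local families $\fP_q$ with $v(\fP)\leq\sum_qv(\fP_q)$.

\begin{lem}\label{order}
Let $\fP$ be a local family of length $b$. Suppose that some member $P$ is generated by $t$ elements and is killed by a function of order $o$ at its support. Then $v(\fP)\leq 9\,t\,o\,b$.
\end{lem}

\begin{proof}
By Weierstrass preparation, in general linear coordinates $P$ is generated by $to$ elements over $T=\CC[x,y]$. The commuting pairs of matrices form a variety of dimension $b^2+b$ \cite{MT}, and $\dim\End_T(P)\leq tob$. So $\delta(\fP)\leq(to+1)b$.

Filter $P$ with at most $to$ cyclic quotients $T/I_i$, of lengths $b_i$. The module $(T/I_i)^\vee\otimes_T(T/I_k)^\vee$ is dual to $\Tor_2^T(T/I_i,T/I_k)$. The alternating sum of the lengths of the Tor modules is zero, so by (F1)
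\[
|\Tor_2|\leq|\Tor_1|\leq|T/I_iI_k|\leq|T/(I_i\cap I_k)^2|\leq4(b_i+b_k).
\]
Summing over $i$ and $k$ gives $s(\fP)\leq|P^\vee\otimes_TP^\vee|\leq8tob$.
\end{proof}

The next lemma explains the definition of $v$. A \emph{pair of length $d$} is a pair $(N,G)$, where $N=(R/I)^\vee$ has length $d$ and is supported at one point, and $G\subset N$ is a cyclic submodule. Put $J=\Ann G$. Since $N$ has simple socle, $R/J$ is Gorenstein, $G=(R/J)^\vee$, and $(N/G)^\vee=J/I$.

\begin{lem}\label{pairs}
Let $\fP$ be a local family of length $b$ on which $|\Sym^2P^\vee|$ is constant.
\begin{enumerate}
\item[(a)] The pairs of length $d$ with $N/G\in\fP$ form a set of dimension at most $3d+v(\fP)+b$.
\item[(b)] For some $d$, there is an irreducible set of such pairs, of dimension $3d+v(\fP)+b$, whose members satisfy
\begin{equation}\label{proportional}
\varphi(a)\varphi'(a')=\varphi(a')\varphi'(a)
\end{equation}
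for all $j\leq b$, all $\varphi,\varphi'\in\Hom(J,\OO/\mm^j)$, and all $a,a'\in I$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $m\geq b$ be a large odd integer. Let $\mathcal M$ be the space of skew-symmetric $m\times m$ matrices of polynomials of degree at most $e$, where $e\geq b$ is large. We recall the following from \cite{BE:pf,Kle}. Suppose that the submaximal Pfaffians of $\Phi_0\in\mathcal M$ generate an ideal $J$ of finite colength at a point $p$. Then $J$ is Gorenstein and $\coker\Phi_0\cong J$ at $p$. Every Gorenstein ideal supported at $p$ arises in this way. The Hilbert scheme is smooth of dimension $3|R/J|$ at $J$. If $e\geq|R/J|$, then the map sending $\Phi$ near $\Phi_0$ to the part of its Pfaffian scheme near $p$ is a submersion.

The submodules $Z\subset R^m$ such that $W=R^m/Z$ is dual to a member of $\fP$ form an irreducible set $\mathcal Z$ of dimension $\delta(\fP)+mb$. Let $\mathcal E\subset\mathcal Z\times\mathcal M$ be defined by $\operatorname{im}\Phi\subset Z$. The sequence
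\[
\textstyle\bigwedge^2R^m\longrightarrow W\otimes R^m\longrightarrow\Sym^2W\longrightarrow0
\]
is exact. So, for fixed $Z$, this condition is linear in $\Phi$ of codimension $mb-s(\fP)$. Hence $\mathcal E$ is irreducible of dimension $\dim\mathcal M+\delta(\fP)+s(\fP)$.

If $(Z,\Phi)\in\mathcal E$ and the Pfaffian ideal $J$ has finite colength at the support of $W$, then $I=\ker(J\to W)$ defines a pair. For given $d$ and large $m,e$, every pair in (a) is obtained in this way, from a set of dimension $\dim\mathcal M-3(d-b)$. Since
\[
3(d-b)+\delta(\fP)+s(\fP)=3d+v(\fP)+b,
\]
this proves (a).

For (b), fix $m$. The fiber of $\mathcal E$ over $Z$ contains the general skew matrix of forms of degree $b$ centered at the support of $W$. So on a dense open subset of $\mathcal E$ the colength of $J$ is finite, constant, and bounded independently of $e$. For large $e$, this subset yields a set of pairs of the stated dimension.

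Shrink it so that, for each $j\leq b$, the rank of $\Phi$ on $(\OO/\mm^j)^m$ is maximal in the fiber over $Z$. Then every matrix in this fiber maps the kernel of $\Phi$ into its image. Elements $\varphi,\varphi'$ of $\Hom(J,\OO/\mm^j)$ are vectors in the kernel, and the kernel is orthogonal to the image. For $z,z'\in Z$, the matrix $z\wedge z'$ lies in the fiber after truncation modulo $\mm^b$. Therefore $\varphi(z)\varphi'(z')=\varphi(z')\varphi'(z)$. As $Z$ maps onto $I$ locally, \eqref{proportional} follows.
\end{proof}

The remaining two lemmas compare certain modules with three generators to cyclic modules. We write $\Fitt_i$ for Fitting ideals. If $P$ has three generators, then $\Fitt_2(P)$ is the ideal of entries of a presentation matrix.

\begin{lem}\label{approx}
There is an integer $\sigma$, depending only on $\ell$, with the following property. Let $P$ be an $\OO$-module with a presentation matrix that has three rows. Suppose that the matrix contains a $3\times3$ block $\kappa$ whose $2\times2$ minors generate an ideal of colength at most $4\ell$, and that $\Ann P\subset\mm^\sigma$. Then, with $\cc'=\Fitt_2(P)$,
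\[
P/\mm^{\ell+2}P\cong\cc'/\mm^{\ell+2}\cc'.
\]
\end{lem}

\begin{proof}
Put $i=4\ell+2$ and $i'=i+8\ell$. All $3\times3$ minors of the presentation lie in $\Ann P\subset\mm^\sigma$. By strong Artin approximation \cite[Theorem 6.1]{Art}, we can choose $\sigma\geq i'$ so that every $3\times 3$ matrix with determinant in $\mm^\sigma$ is congruent modulo $\mm^{i'}$ to a matrix with determinant zero. Let $\tilde\kappa$ be such a matrix for $\kappa$. It has the same ideal of $2\times2$ minors as $\kappa$.

The adjugate of $\tilde\kappa$ has rank one. Since $\OO$ is factorial, it is the product $w\pi$ of a column $w$ and a row $\pi$. The entries of each of $w$ and $\pi$ generate an ideal of colength at most $4\ell$, possibly the unit ideal. By the criterion of \cite{BE:exact}, the complex
\[
0\longrightarrow\OO\xrightarrow{\ w\ }\OO^3\xrightarrow{\ \tilde\kappa\ }\OO^3\xrightarrow{\ \pi\ }\OO
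\]
is exact. So $\coker\tilde\kappa$ is the image $\cc''$ of $\pi$, which is a complete intersection or the unit ideal.

Let $r$ be any relation of $P$. The entries of $\operatorname{adj}(\kappa)r$ lie in $\mm^\sigma$, so those of $w\,\pi(r)$ lie in $\mm^{i'}$. Some entry of $w$ has order at most $4\ell$. Hence $\pi(r)\in\mm^{i'-4\ell}\subset\mm^i\cc''$, and $P/\mm^iP\cong\cc''/\mm^i\cc''$. It follows that
\[
\Fitt_2(P)+\mm^i=\Fitt_2(\cc'')+\mm^i=\cc''.
\]
Since $\mm^i\subset\mm\cc''$, we get $\Fitt_2(P)=\cc''$.
\end{proof}

\begin{lem}\label{extend}
Let $\fP$ be a local family of length $b$. Suppose that some member satisfies $P/\mm^{\ell+2}P\cong\cc'/\mm^{\ell+2}\cc'$, for an ideal $\cc'$ of colength $\ell'\leq\ell$. Then there is a family $\fN$ of cyclic modules of length $b+\ell'$ with $v(\fN)\geq v(\fP)-C$.
\end{lem}

\begin{proof}
We may assume that $\fP$ is stable under translations and homotheties, because enlarging it in this way does not decrease $v$. Let $P$ be supported at the origin. For $i\leq\ell$, let $P^i\subset P$ be the preimage of $\cc'\cap\mm^i$. For $i\geq\ell$, let $P^i=\mm^{i-\ell}P^\ell$. The associated graded module $\widehat P$ is a limit of homothetic images of $P$, so it lies in the closure $\overline\fP$.

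The module $\widehat P$ is generated in degrees at most $\ell$, and it agrees with $\hat\cc=\gr\cc'$ in degrees at most $\ell+1$. Since $\hat\cc\supset\mm^\ell$, the generators and relations of $\hat\cc$ have degree at most $\ell+1$. Therefore $\widehat P\cong\hat\cc/\hat\bb$ for some ideal $\hat\bb\subset\hat\cc$. The cyclic module $R/\hat\bb$ is an extension of $B=R/\hat\cc$ by $\widehat P$.

Fix matrices for $B$. Consider the set $\mathcal V$ of commuting block triangular triples with one diagonal block $P'\in\overline\fP$, defining a submodule, and the other equal to $B$. The off-diagonal block is a $1$-cocycle of the Koszul complex
\[
L\longrightarrow L^3\longrightarrow L^3\longrightarrow L,\qquad L=\Hom_\CC(B,P'),
\]
which computes $\Ext^\bullet_R(B,P')$. At $P'=\widehat P$ the last map has rank $b\ell'-h$, where
\[
h=|\Ext^3(B,\widehat P)|=|\Hom(\widehat P,B)|\leq|\Hom(\hat\cc,B)|\leq C.
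\]
For $P'$ near $\widehat P$, the last map stays injective on a fixed subspace of dimension $b\ell'-h$. The cocycle condition therefore needs to be imposed only modulo this subspace. It amounts to $2b\ell'+h$ equations in $3b\ell'$ unknowns. So $\mathcal V$ has a component through $R/\hat\bb$ of dimension at least $\dim\fP+b\ell'-h$.

Let $\fN$ consist of the conjugates of the cyclic modules in this component. To put a cyclic module in block form, one chooses a surjection onto $B$, a basis of its kernel, and lifts of the basis of $B$. These choices depend on at most $\ell'+b^2+b\ell'$ parameters. Hence $\delta(\fN)\geq\delta(\fP)-h-\ell'$. The dual of each member of $\fN$ surjects onto the dual of a member of $\overline\fP$, so $s(\fN)\geq s(\fP)$.
\end{proof}

\section{A retraction onto the punctual Hilbert scheme}\label{retraction}

In this section we prove Theorem~\ref{transfer}. Fix a complete intersection $\cc=(c_1,c_2,c_3)\in H^\ell_0$. We begin by choosing the extremal family.

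Let $u$ be an integer, which will be taken large in terms of $\ell$. The translates of $R/\mm^u$ form a local family of length $b_u=\binom{u+2}{3}$ with $\delta=3-b_u$. The dual of $R/\mm^u$ needs $\binom{u+1}{2}$ generators, so this family has $v\geq u^4/8-5b_u$.

Among the local families of cyclic modules of length $b$, with $1\leq b\leq b_u$, choose one that maximizes $v/b^{7/6}$. From now on $b$ is its length, and $\rho=v/b$. Comparison with $R/\mm^u$ gives $\rho\geq u^{1/2}b^{1/6}/C$. Thus
\begin{equation}\label{rho}
\rho\to\infty\ \text{ as }u\to\infty,\qquad b\leq C\rho^3 .
\end{equation}
By maximality and additivity, every family $\fN$ of cyclic modules of length $b'\leq b$, local or not, satisfies
\begin{equation}\label{extremal}
v(\fN)\leq\rho\,b'\,(b'/b)^{1/6}.
\end{equation}

Apply Lemma~\ref{pairs}(b) to a dense subfamily of the chosen family, and translate the resulting pairs to the origin. We get an irreducible set $\fB$ of pairs $(N,G)$ of some length $d$, supported at the origin and satisfying \eqref{proportional}, with
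\begin{equation}\label{dimB}
\dim\fB\geq3d+\rho b+b-3.
\end{equation}
For each of them $N/G\cong\OO/\bb$, and Lemma~\ref{order} gives $\bb\subset\mm^U$ with $U=\lfloor\rho/9\rfloor$. Put
\[
j=\lfloor U/5\rfloor,\qquad\qq=\mm^j\cc,\qquad n=d-\ell .
\]
For $(N,G)\in\fB$, choose a generator $F$ of $G$ and an element of $N$ that generates $N/G$. They define a surjection $\OO^2\to N$. Let $K$ be its kernel.

\begin{lem}\label{bounded}
The image of $\Hom(K,\OO/\mm^j)\to\Hom(K,\OO/\mm^\ell)$ has dimension at most $C$.
\end{lem}

\begin{proof}
Let $I=\Ann N$ and $J=\Ann G$ in $\OO$. We have $I\subset J\subset K$ and $K/J\cong\bb$. Put $Q=K/I$. Since $\bb^2\subset\mm^j\bb$, (F1) gives $|Q/\mm^jQ|\leq8b$.

By a \emph{minor} of homomorphisms $\varphi_1,\dots,\varphi_r$ we mean a determinant $\det(\varphi_k(q_l))$, for elements $q_1,\dots,q_r$ of their source. Suppose that $i\leq j$ and that $r$ homomorphisms $Q\to\OO/\mm^i$ have a minor of order at most $i/2$. The image of $Q\to(\OO/\mm^i)^r$ contains that minor times $(\OO/\mm^i)^r$, so it has length at least $ri^3/48$. Therefore
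\begin{equation}\label{rankbound}
r\leq384\,b/i^3.
\end{equation}
By \eqref{rho}, we can choose an integer $r_1>384b/j^3$ independently of $u$. Put $i=\lceil j/(4r_1+4)\rceil$. We can also choose $r_2>\max(r_1,384b/i^3)$ independently of $u$.

Suppose that the image in the lemma has dimension at least $r_2|\OO/\mm^\ell|$. Evaluate its elements on a set of generators of $K$, and take the homogeneous parts of lowest degree of the resulting vectors. These span a space of the same dimension, consisting of vectors of polynomials of degree less than $\ell$. So their rank over the fraction field of $R$ is at least $r_2$. Hence, for each $r\leq r_2$, there are $r$ homomorphisms $K\to\OO/\mm^j$ with a minor of order less than $r\ell$.

If every homomorphism $K\to\OO/\mm^j$ vanishes on $I$ modulo $\mm^i$, then the case $r=r_2$ contradicts \eqref{rankbound} for large $u$.

Otherwise $\alpha=\varphi_0(a_0)$ has order less than $i$, for some $\varphi_0$ and some $a_0\in I$. By \eqref{proportional}, the homomorphism $\alpha\varphi-\varphi(a_0)\varphi_0$ factors through $Q$ for every $\varphi$. Apply this to $r_1+1$ homomorphisms as above. The matrix $(\alpha\varphi_k(q_l))$ has determinant of order at most $j/4+(r_1+1)\ell\leq j/2$. It differs from the matrix of the modified homomorphisms by the product of a column and a row. So the latter matrix has an $r_1\times r_1$ minor of order at most $j/2$. This contradicts \eqref{rankbound}, applied with $j$ in place of $i$.
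\end{proof}

Let $\EE\subset R^\vee$ be the injective hull of $\OO/\mm$, and let $\EE[\mathfrak a]=(\OO/\mathfrak a)^\vee$ be the submodule killed by $\mathfrak a$. Define
\[
N^\flat=G+\qq N,\qquad N^\sharp=\{e\in\EE\mid\qq e\subset N\},\qquad X=N^\sharp/N .
\]
After shrinking $\fB$, we may assume that $|X|$ is constant.

\begin{lem}\label{split}
We have $N^\sharp/N^\flat\cong\OO/\qq\oplus X$, where the first summand is $N/N^\flat$.
\end{lem}

\begin{proof}
Put $i=j+\ell$. Then $\mm^i\subset\qq$, and $4i\leq U$ for large $u$. Multiplication of $e\in N^\sharp$ by the elements of $\qq$ gives a homomorphism
\[
\theta:\qq\longrightarrow N\longrightarrow\OO/\bb\longrightarrow\OO/\mm^U.
\]
From $y^i\theta(x^i)=x^i\theta(y^i)$ we get $\theta(x^i)\equiv ax^i$ modulo $\mm^{U-i}$, for some $a\in\OO$. From $x^i\theta(q)=q\theta(x^i)$ we then get $\theta(q)\equiv aq$ modulo $\mm^{U-2i}$, for all $q\in\qq$. This congruence determines $a$ modulo $\mm^{U-3i}\subset\qq$. So $e\mapsto a$ is a homomorphism $N^\sharp\to\OO/\qq$. It extends the projection $N\to N/N^\flat=\OO/\qq$, and gives the splitting.
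\end{proof}

We now construct a family of points of $H^n$ over $H^\ell_0$. Since $N$ has simple socle, it has a resolution
\[
0\longrightarrow\OO\longrightarrow\OO^f\xrightarrow{\ \Psi\ }\OO^{f+1}\longrightarrow\OO^2\longrightarrow N\longrightarrow0
\]
with $\coker\Psi=K$. The modules $\Tor_i(N,\EE)$ vanish except for $\Tor_3(N,\EE)\cong N$. So $\EE/N$ is the kernel of $\Psi$ on $\EE^f$, and $X$ is the kernel of $\Psi$ on $\EE[\qq]^f$.

The map $\EE[\mm^\ell]^{f+1}\to K\otimes\EE[\qq]$ is dual to $\Hom(K,\OO/\qq)\to(\OO/\mm^\ell)^{f+1}$. By Lemma~\ref{bounded} its rank is at most $C$. Hence there is a subspace $V\subset\CC^{f+1}$ of codimension at most $C$ such that
\[
V\otimes\EE[\mm^\ell]\subset\Psi(\EE[\qq]^f).
\]
Every $\cc'\in H^\ell_0$ contains $\mm^\ell$. Therefore the spaces
\[
\Xi(\cc')=\{\xi\in\EE[\qq]^f\mid\Psi\xi\in V\otimes\EE[\cc']\}
\]
form a vector bundle of rank $|X|+\ell\dim V$ over $H^\ell_0$.

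An element $\xi\in\Xi(\cc')$ defines a homomorphism $\cc'/\qq\to X$ by $a\mapsto a\xi$. Let $N(\cc',\xi)\subset N^\sharp$ be the preimage of its graph under the isomorphism of Lemma~\ref{split}. This is a submodule of $\EE$ of length $n$ that contains $G$. We obtain a morphism from the total space of $\Xi$ to $H^n$.

For $N'=N(\cc,\xi)$ we have $G+\mm^jN'\subset N^\flat$. The equality
\begin{equation}\label{flat}
G+\mm^jN'=N^\flat
\end{equation}
holds for $\xi=0$, hence for general $\xi$. The graph determines $\xi$ modulo $\EE[\cc]^f$. So, for fixed $(N,G)$, the modules $N(\cc,\xi)$ satisfying \eqref{flat} form a set of dimension at least
\begin{equation}\label{manyxi}
|X|+\ell\dim V-\ell f\geq|X|-C.
\end{equation}

\begin{lem}\label{base}
We can choose $(N,G)\in\fB$ and $N_0=N(\cc,\xi_0)$ satisfying \eqref{flat}, so that every irreducible component of $H^n$ through $N_0$ has dimension at least $3n+\rho b-C$.
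\end{lem}

\begin{proof}
Let $H'$ be the union of the components of dimension less than $3n+\rho b-C_1$, and suppose that all these modules $N(\cc,\xi)$ lie in $H'$. Consider the constructible set of triples $(N,G,N')$ with $(N,G)\in\fB$, $N'\in H'$ and $G\subset N'\subset\EE$, satisfying \eqref{flat}. By \eqref{manyxi}, its dimension is at least $\dim\fB+|X|-C$.

Given $N'$, the submodule $G$ depends on at most $b$ parameters, by (F2). Then \eqref{flat} determines $N^\flat$. By Lemma~\ref{split}, $N/N^\flat$ is a cyclic submodule of colength $|X|$ in the part of $\EE/N^\flat$ killed by $\qq$. So $N$ depends on at most $|X|$ parameters. With \eqref{dimB} we get
\[
\dim H'\geq\dim\fB-b-C\geq3n+\rho b-3-C .
\]
This is a contradiction if $C_1\geq C+3$.
\end{proof}

Fix this choice. Let $\mathbf H$ be the total space of the vector bundle over $H^n$ whose points are the pairs $(N',F')$ with $F'\in N'$. The modules $P'=N'/RF'$ are the fibers of a coherent sheaf on $\mathbf H\times\CC^3$ with support finite over $\mathbf H$. At the point $(N_0,F)$ the fiber $P_0=N_0/G$ has length $b-\ell$, and by \eqref{flat}
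\[
P_0/\mm^jP_0\cong\cc/\mm^j\cc .
\]
So $P_0$ has three generators, and three of its relations are congruent modulo $\mm^j$ to the Koszul relations of $\cc$. For large $u$, their $2\times2$ minors generate $\cc^2$, which has colength $4\ell$. Also $\Fitt_2(P_0)=\cc$.

By semicontinuity, the following hold for $(N',F')$ near $(N_0,F)$. The length of $P'$ is at most $b-\ell$. The colength of $\Fitt_2(P')$ is at most $\ell$. At each point of its support, $P'$ has a presentation with three rows and a block $\kappa$ as in Lemma~\ref{approx}.

\begin{lem}\label{forcing}
For all $(N',F')$ near $(N_0,F)$, the ideal $\Fitt_2(P')$ has colength $\ell$ and is supported at one point.
\end{lem}

\begin{proof}
The condition is closed near $(N_0,F)$. So we may assume that $N'$ is general in a component $\mathcal C$ of $H^n$ through $N_0$, and that $F'$ is general. Write $N'=\bigoplus N'_q$ and $P'=\bigoplus P'_q$ according to the points $q$ of the support. Let $b_q=|P'_q|$, and let $\ell_q$ be the colength of $\Fitt_2(P'_q)$. Then
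\[
\sum b_q\leq b-\ell,\qquad\sum\ell_q\leq\ell .
\]

As $N'$ and $F'$ vary, $P'_q$ moves in a local family $\fP_q$. By (F2) and Lemma~\ref{pairs}(a), $N'_q$ depends on at most $3|N'_q|+v(\fP_q)$ parameters, where $v(\fP_q)=0$ if $b_q=0$. Lemma~\ref{base} therefore gives
\begin{equation}\label{lower}
\sum_qv(\fP_q)\geq\dim\mathcal C-3n\geq\rho b-C .
\end{equation}

Let $\sigma$ be as in Lemma~\ref{approx}. Call $q$ \emph{special} if $\Ann P'_q\subset\mm_q^\sigma$ and $\ell_q>0$. If $q$ is not special, then $v(\fP_q)\leq\rho b_q$. Indeed, if $\Ann P'_q\not\subset\mm_q^\sigma$, then Lemma~\ref{order} gives $v(\fP_q)\leq27\sigma b_q$, and $27\sigma\leq\rho$ for large $u$. In the remaining case $P'_q$ is cyclic by Lemma~\ref{approx}, and \eqref{extremal} applies.

If $q$ is special, then Lemmas~\ref{approx} and~\ref{extend}, together with \eqref{extremal}, give
\begin{equation}\label{special}
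v(\fP_q)\leq\rho\,(b_q+\ell_q)\Big(\frac{b_q+\ell_q}{b}\Big)^{1/6}+C .
\end{equation}
There are at most $\ell$ special points. Let $\ell^*$ be the sum of their $\ell_q$. Adding up,
\[
\sum_qv(\fP_q)\leq\rho\,(b-\ell+\ell^*)+C .
\]
For large $u$, \eqref{rho} and \eqref{lower} force $\ell^*=\ell$.

If there were two special points, one of them would have $b_q+\ell_q\leq b/2$. Since $2^{-1/6}<9/10$, \eqref{special} would improve the last bound by $\rho/10$. This again contradicts \eqref{lower}. So there is exactly one special point, and it has $\ell_q=\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transfer}]
Since $\mathbf H$ is reduced, Lemma~\ref{forcing} shows that
\[
\gamma(N',F')=\Fitt_2(N'/RF')
\]
is a holomorphic map from the germ of $\mathbf H$ at $(N_0,F)$ to $H^\ell$.

We check that $\gamma$ does not depend on $F'$. Let $F_1\in N_0$ lift $c_1\in\cc/\mm^j\cc$. The entries of the last two rows of the Koszul matrix generate $\cc$, so $\Fitt_1(N_0/(RF+RF_1))=\cc$. For $F''\in N'$ near $F_1$, the ideal $\Fitt_1(N'/(RF'+RF''))$ has colength at most $\ell$ and is contained in $\gamma(N',F')$. Hence the two ideals are equal. It follows that $\gamma(N',F'+tF'')=\gamma(N',F')$ for small $t$. The vectors $F''$ fill an open subset of $N'$, so $\gamma$ is constant along the fibers of $\mathbf H\to H^n$.

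Translating the support of $\gamma$ to the origin, we obtain a holomorphic map $(H^n,N_0)\to(H^\ell_0,\cc)$.

Choose a local section $\xi(\cc')$ of $\Xi$ through $\xi_0$, and send $\cc'$ to $N'=N(\cc',\xi(\cc'))$. The module $N'/RF$ surjects onto $\cc'/\qq$, and $\qq\subset\cc'^2$. So
\[
\gamma(N',F)\subset\Fitt_2(\cc'/\qq)=\cc'.
\]
Both ideals have colength $\ell$, so they are equal. This gives the required section.
\end{proof}

\section{Complete intersections in the punctual Hilbert scheme}

In this section we deduce Theorem~\ref{punctual} from Proposition~\ref{genus} and Lemma~\ref{cone}. We may assume that $Y$ is affine. For an arrangement $\Lambda$ of lines in $\PP^2$, let $\mathcal R$ be the reduced space of arrangements with the same concurrences. By Mn\"ev's theorem in the form of \cite[Th\'eor\`eme I.14]{Laf}, we can choose $\Lambda$ so that $PGL_3$ acts freely on $\mathcal R$, and the quotient is an open subset of some $Y_\CC\times\CC^e$ that surjects onto $Y_\CC$. It is therefore enough to show that each germ $(\mathcal R,\Lambda)$ is a retract of some $(H^\ell_0,\cc)$.

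\medskip
\emph{Step 1: a plane curve.} The $2\times2$ minors of a general $2\times3$ matrix of ternary quadrics span the net of quartics through twelve reduced points. This net defines a morphism of degree $4$ from the blow-up of these points to $\PP^2$, and it maps the exceptional curves isomorphically onto lines. Choose general coordinates on the target and pull back $\Lambda$. We get a plane curve $\Delta$ whose components are smooth quartics meeting pairwise transversally. We use the same letter for a plane curve and its equation.

Let $B$ be a general curve of large degree $\beta$ having the same multiplicity as $\Delta$ at each singular point of $\Delta$. Let $q_1,q_2,\dots$ be all the points of $B\cap\Delta$, and let $\mu_i\geq1$ be the multiplicity of $\Delta$ at $q_i$. On the blow-up of the $q_i$, the strict transforms of $B$ and $\Delta$ are disjoint. Put $\beta'=\beta-\deg\Delta\geq2$, and
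\[
D_0=B^3+\Delta^3Q,\qquad D=\Delta\cdot D_0,\qquad k=\deg D,\qquad m_i=4\mu_i,
\]
where $Q$ is a general form of degree $3\beta'$.

By Bertini's theorem, the strict transform of $D_0$ is smooth and irreducible, transverse to the exceptional curves, and disjoint from the strict transform of $\Delta$. Its self-intersection is $9\beta\beta'$, and its canonical degree is at least $-9\beta$. So every component of $D$ has genus at least $2$. The singularities of $D$ are ordinary points $q_i$ of multiplicity $m_i\geq4$.

\medskip
\emph{Step 2: a complete intersection.} For each value $m$ taken by the $m_i$, choose a form $h_m$ of degree $k+m$ that is nonzero at the $q_i$ with $m_i=m$, and has multiplicity at least $m_i$ at the $q_i$ with $m_i>m$. The latter points are singular points of $\Delta$, so for large $\beta$ we can take a product of linear forms. Put
\[
g_0=D+\sum_mh_m,\qquad S_0=\{g_0=0\}\subset(\CC^3,0).
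\]
On the blow-up of the origin, with exceptional plane $t=0$, the strict transform of $S_0$ is $D+\sum t^mh_m=0$. Along that plane it is singular only at the $q_i$. Its projectivized tangent cone at $q_i$ is a smooth plane curve of degree $m_i$. So blowing up the $q_i$ gives a resolution $\widetilde S$ with simple normal crossings.

In the twice blown-up threefold, let $E_0$ be the strict transform of the first exceptional plane, and let $E_i$ be the exceptional plane over $q_i$. Let $a$ exceed the number of the $q_i$, and put
\[
A=aE_0+(a+1)\sum_{i\geq1}E_i .
\]
Then $-A$ is relatively ample. A function is a section of $\OO(-\nu A)$ if and only if it has order at least $\nu a$ and its component of degree $\nu a+e$ has multiplicity at least $\nu-e$ at every $q_i$, for all $e\geq 0$. These linear conditions are independent for all positions of the $q_i$.

Take $\nu\gg0$ and $f_1,f_2$ as in Proposition~\ref{genus}, and let $\cc=(g_0,f_1,f_2)\in H^\ell_0$. By Serre vanishing, after adding multiples of $g_0$ and terms of high order, we may assume that $f_1,f_2$ are polynomial sections of $\OO(-\nu A)$ on the threefold. This affects neither $\cc$ nor the conclusion of the proposition.

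Now let $\Lambda$ move in $\mathcal R$, keeping the net fixed. The singular points of $\Delta$ move holomorphically and keep their multiplicities. They impose independent conditions on $B$, so $B$ extends holomorphically. The same then holds for the $q_i$, for $D$, for the $h_m$, and for $f_1,f_2$. The functions $f_1,f_2$ still generate $\OO_{\widetilde S}(-\nu A)$, so the colength at the origin remains $\ell$. We obtain a holomorphic map
\[
\iota:(\mathcal R,\Lambda)\longrightarrow(H^\ell_0,\cc).
\]

\medskip
\emph{Step 3: the retraction.} For $\cc'\in H^\ell_0$ near $\cc$, choose local generators $(g',f_1',f_2')$ that depend algebraically on $\cc'$ and specialize to $(g_0,f_1,f_2)$. Among the partial derivatives of order $m_i-1$ of a local equation of $D$, two have independent differentials at $q_i$. The same derivatives of the degree $k$ part $D'$ of $g'$ define a point $q_i'$ that depends holomorphically on $\cc'$. It is the only point near $q_i$ at which $D'$ can have multiplicity $m_i$.

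We claim that $g'$ has order $k$, and that $D'$ has multiplicity $m_i$ at each $q'_i$. These are closed analytic conditions near $\cc$, so it suffices to check them along algebraic curves in $H^\ell_0$ through $\cc$. Let $S_t$ be the corresponding family of surfaces.

By Proposition~\ref{genus}, $p_g(S_t,0)\geq p_g(S_0,0)$. So equality holds in Lemma~\ref{cone}, and the origin is the only non-rational singular point of $S_t$ near $0$. The lemma applies to every component of $D$. Hence the projectivized tangent cone of $S_t$ at the origin has degree at least $k$, and $g'$ has order $k$.

Let $S_t'$ be the strict transform of $S_t$ in the blow-up of the origin. Its dualizing sheaf is $\OO(-(k-2)E_0)$, whose direct image is $\mm^{k-2}\OO_{S_t}$ and whose higher direct images vanish. This gives the standard formula
\[
p_g(S_t,0)=\binom k3+\sum_{p\in S_t'\cap E_0}p_g(S_t',p).
\]
The left side is constant in $t$. So equality holds in Lemma~\ref{cone} for the family $S_t'$ at each $q_i$, and all nearby non-rational points lie on $E_0$. A smooth plane curve of degree $m_i\geq4$ has genus at least $3$. The lemma therefore gives a point of $S'_t\cap E_0$ near $q_i$ at which $S_t'$ has multiplicity at least $m_i$. The curve $D'=S_t'\cap E_0$ has multiplicity at least $m_i$ there. This proves the claim.

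Blow up the sections $q_i'$ in the family of planes over the reduced germ $(H^\ell_0,\cc)$. The strict transforms of the curves $D'$ form a proper flat family with smooth central fiber. So each connected component of that fiber extends to a family of curves of constant class. In particular, each quartic in $\Delta$ extends to a family of quartics through the points $q_i'$ corresponding to those $q_i$ that it contains.

All these quartics pass through the twelve deformed base points, which still determine a net. Trivialize these nets locally over the space of $12$-tuples of points. Our quartics then become lines in $\PP^2$. They satisfy every concurrence of $\Lambda$, because the corresponding quartics share a point $q_i'$ that is not a base point. We have defined a holomorphic map $(H^\ell_0,\cc)\to(\mathcal R,\Lambda)$, and it is a left inverse of $\iota$. \qed

\section{Proof of Proposition~\ref{genus}}

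In this section we compare two estimates for the rank of a $2$-form. For an isolated singularity $S=\{g=0\}$, let $\omega_g$ be the Poincar\'e residue of $dx\,dy\,dz/g$. Let $\mathcal J(g)$ be the ideal of germs $h$ at the origin such that $h\omega_g$ is regular on a resolution. Its colength is $p_g(S,0)$.

Choose $\kappa\geq\deg g_0$ larger than the Milnor number of $g_0$ plus one. Let $\mathcal G$ be the space of polynomials of degree at most $\kappa$ that vanish at the origin, and put $m=\dim\mathcal G$. By finite determinacy, a germ through the origin whose jet is near that of $g_0$ is carried to an element of $\mathcal G$ near $g_0$ by a change of coordinates near the identity. So we may assume that $g'\in\mathcal G$. Note that $m$ does not depend on $\nu$.

We may also truncate $f'=(f_1',f_2')$ so that it lies in the space $\mathcal F$ of pairs of polynomials of degree at most $\ell+1$. Let $\mathcal Y\subset\mathcal G\times\mathcal F$ be the locally closed set on which $(g,f_1,f_2)$ has colength $\ell$ at the origin and $g=0$ has at most an isolated singularity there. Let $\mathcal H$ be the space of polynomials of degree at most $p_g(S_0,0)$.

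For $(g,f,h)\in\mathcal Y\times\mathcal H$ and $\tau,\tau'\in\mathcal F$, consider the Grothendieck residue
\[
\Theta(\tau,\tau')=\Res_0\frac{h\,(\tau_1\tau_2'-\tau_2\tau_1')\,dx\,dy\,dz}{g\,f_1f_2}.
\]
Taking the sum of the residues at the nearby zeros extends $\Theta$ holomorphically to a neighborhood of $(g,f,h)$ in $\mathcal G\times\mathcal F\times\mathcal H$. We regard it as a $2$-form there, depending only on the $\mathcal F$-components of tangent vectors.

\begin{lem}\label{isotropic}
If $h\in\mathcal J(g)$, then $\Theta$ vanishes on every holomorphic family of pairs $f$ with $(g,f)\in\mathcal Y$, for fixed $g$ and $h$.
\end{lem}

\begin{proof}
Let $\widehat S$ be a resolution of a small representative of $\{g=0\}$. On it $\omega=h\omega_g$ is holomorphic. Let $\mathcal U\subset\mathcal F$ be a small neighborhood of a given pair. A general pair in $\mathcal U$ has $\ell$ simple zeros $p_1,\dots,p_\ell$ on the surface, away from the origin. Under a variation $\tau$, the zero $p_i$ moves by the vector $-(df)^{-1}\tau(p_i)$. Hence $\Theta=\pm\sum p_i^*\omega$ near such a pair.

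Let $\mathcal U'$ be a resolution of the closure of the set of these tuples $(f,p_1,\dots,p_\ell)$ in $\mathcal U\times\widehat S^\ell$. Then $\mathcal U'\to\mathcal U$ is proper and surjective, and the identity $\Theta=\pm\sum p_i^*\omega$ holds on all of $\mathcal U'$. Any irreducible analytic set of pairs $f$ with $(g,f)\in\mathcal Y$ is dominated by an irreducible analytic subset of $\mathcal U'$. Each $p_i$ maps this subset into the fiber of $\widehat S$ over the origin, which has dimension at most one. So the forms $p_i^*\omega$ vanish on it.
\end{proof}

Put $L=\OO_{\widetilde S}(-\nu A)$. Let $\mathcal P\subset\mathcal F$ be the linear space of pairs that pull back to sections of $L$. Let $\mathcal P^\circ\subset\mathcal P$ be the set of pairs that generate $L$, and for which the zero curve $\Gamma$ of the section $f_1$ meets the exceptional curve transversally, away from its nodes. For $\nu\gg0$ this set is open and dense, and $\{g_0\}\times\mathcal P^\circ\subset\mathcal Y$.

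\begin{lem}\label{bigrank}
Let $\nu\gg0$. If $f\in\mathcal P^\circ$ and $h\notin\mathcal J(g_0)$, then the restriction of $\Theta$ to $\mathcal P$ has rank greater than $2m$ at $(g_0,f,h)$.
\end{lem}

\begin{proof}
Put $\omega=h\omega_{g_0}$, and let $\eta$ be the Poincar\'e residue of $\omega f_2/f_1$ along $\Gamma$. For sections $w,w'$ of $L$, taking residues in two steps gives
\[
\Theta\big((w,0),(0,w')\big)=\pm\sum_p\operatorname{res}_p\Big(\frac w{f_2}\,\frac{w'}{f_2}\,\eta\Big),
\]
where $p$ runs over the points of $\Gamma$ on the exceptional curve. The left side depends only on the classes of $w,w'$ modulo $\mm^\ell$, so the bound on degrees in $\mathcal P$ is no restriction.

Let $\Pi\subset\Gamma$ be the polar divisor of $\eta$. The residue pairing defined by $\eta$ is perfect on $\OO_\Pi$. The cokernel of $H^0(L)\to H^0(L|_\Gamma)$ embeds in $H^1(\OO_{\widetilde S})$. So the rank in question is at least $\deg\Pi-2p_g(S_0,0)$.

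Write $\operatorname{div}\omega=Z+\sum k_l\Gamma_l$, where the $\Gamma_l$ are the exceptional curves and $Z$ is effective and contains none of them. The $k_l$ are bounded below independently of $h$. Since $h\notin\mathcal J(g_0)$, some $k_i$ is negative. Then
\[
Z\cdot\Gamma_i=K_{\widetilde S}\cdot\Gamma_i-k_i\Gamma_i^2-\sum_{l\neq i}k_l\,\Gamma_l\cdot\Gamma_i
\]
is bounded above independently of $h$ and $\nu$. The form $\eta$ has a pole at each point of $\Gamma\cap\Gamma_i$ outside $Z$. Thus
\[
\deg\Pi\geq\nu(-A\cdot\Gamma_i)-Z\cdot\Gamma_i,
\]
which tends to infinity with $\nu$, uniformly in $f$ and $h$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{genus}]
Let $\mathcal W\subset\mathcal Y\times\mathcal H$ be the set on which $h\in\mathcal J(g)$. It is constructible, because a family of surfaces can be resolved simultaneously over the strata of a stratification of its base.

By Lemma~\ref{isotropic}, at a general point of each component of $\mathcal W$ the form $\Theta$ vanishes on the tangent space to the fiber of $\mathcal W\to\mathcal G$. This subspace has codimension at most $m$. So the exterior power $\Theta^{m+1}$ vanishes on a dense open subset of the closure $\overline{\mathcal W}$. Pulling back to a resolution, we see that it vanishes on every smooth subvariety of $\overline{\mathcal W}$.

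Consider the constructible set of points $(g_0,f,h)\in\overline{\mathcal W}$ with $f\in\mathcal P^\circ$ and $h\notin\mathcal J(g_0)$. If it dominated $\mathcal P$, then some smooth stratum of it would map submersively to $\mathcal P$. At its points $\Theta$ would have rank at most $2m$ on $\mathcal P$, contrary to Lemma~\ref{bigrank}. So we can choose $f\in\mathcal P^\circ$ outside its image.

Suppose that points $(g',f')\in\mathcal Y$ with $p_g(\{g'=0\},0)<p_g(S_0,0)$ converge to $(g_0,f)$. A limit of the spaces $\mathcal J(g')\cap\mathcal H$ has codimension less than $p_g(S_0,0)$ in $\mathcal H$. The space $\mathcal J(g_0)\cap\mathcal H$ has codimension exactly $p_g(S_0,0)$. So the limit contains some $h\notin\mathcal J(g_0)$, and $(g_0,f,h)\in\overline{\mathcal W}$. This contradicts the choice of $f$.
\end{proof}

\section{Proof of Lemma~\ref{cone}}

In this section we use a minimal model of the total space $\mathcal S$ of the family, and we work near the origin.

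\begin{proof}[Proof of Lemma~\ref{cone}]
After a base change, the singular points of the fibers form sections. Semistable reduction and the semistable minimal model program \cite[Chapter 7]{KM} give, after a further base change, a projective birational morphism $\pi:\mathcal X\to\mathcal S$ with the following properties. The threefold $\mathcal X$ is terminal, the fiber $X_0$ is reduced, the pair $(\mathcal X,X_0)$ is dlt, and $K_{\mathcal X}$ is $\pi$-nef.

In particular, the general fiber is smooth. The components of $X_0$ are normal with rational singularities. The surface $X_0$ is Cohen--Macaulay, and has simple normal crossings outside a finite set. One component $S'$ of $X_0$ is birational to $S_0$. The others are contracted to the origin, and we call them \emph{compact}.

\medskip
\emph{The inequality.} The module $\mathcal Q=\omega_{\mathcal S}/\pi_*\omega_{\mathcal X}$ is finite over the base, of rank $\sum_pp_g(S_t,p)$. By Grauert--Riemenschneider vanishing, $R^1\pi_*\omega_{\mathcal X}=0$. So there is an exact sequence
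\[
0\longrightarrow\ker(t|_{\mathcal Q})\longrightarrow\pi_*\omega_{X_0}\longrightarrow\omega_{S_0}\longrightarrow\mathcal Q/t\mathcal Q\longrightarrow0 .
\]
The subsheaf $\pi_*\omega_{S'}$ of $\pi_*\omega_{X_0}$ embeds in $\omega_{S_0}$ with colength $p_g(S_0,0)$. Hence
\[
\operatorname{rank}\mathcal Q\leq\dim\mathcal Q/t\mathcal Q\leq p_g(S_0,0).
\]

From now on assume equality. Then $\mathcal Q$ is free over the base and $\pi_*\omega_{X_0}=\pi_*\omega_{S'}$. In other words:
\begin{equation}\label{noforms}
\text{every section of $\omega_{X_0}$ vanishes on the compact components.}
\end{equation}
In particular, a resolution $\widetilde V$ of a compact component $V$ has no nonzero holomorphic $2$-form.

\medskip
\emph{The curve $D$ is not a double curve.} The component $D$ defines a divisorial valuation of $S_0$ whose residue field has genus at least $2$. Since $S'$ has rational singularities, its center on $S'$ is a curve $D'$. Suppose that $D'$ lies on a compact component.

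Form a graph whose vertices are the compact components. Its edges are the double curves of geometric genus at least $2$ between them. The double curves of genus at least $2$ on $S'$ are half-edges. We keep only the connected component of the graph that contains the half-edge $D'$. Write $g(\Gamma)$ for the geometric genus of a curve, and $q(V)=h^1(\OO_{\widetilde V})$. We claim that each vertex satisfies
\begin{equation}\label{hurwitz}
\sum_{\Gamma\subset V}(g(\Gamma)-1)\geq2(q(V)-1),
\end{equation}
where $\Gamma$ runs over the edges and half-edges at $V$.

This is clear if $q(V)\leq1$. If $q(V)\geq2$, then $\chi(\OO_{\widetilde V})<0$, so $\widetilde V$ is ruled over a curve of genus $q(V)$. The exceptional curves of $\widetilde V\to V$ are rational, so they lie in fibers. For a general fiber $T$,
\[
0\leq K_{\mathcal X}\cdot T=-2+(X_0-V)\cdot T .
\]
The double curves on $V$ thus have total degree at least $2$ over the base of the ruling. Now \eqref{hurwitz} follows from the Riemann--Hurwitz formula.

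Sum \eqref{hurwitz} over the vertices. Each edge is counted twice and each half-edge once, and there is at least one half-edge. So $\sum_\Gamma(g(\Gamma)-1)>\sum_V(q(V)-1)$. The graph is connected and has a half-edge, so there are at least as many curves $\Gamma$ as vertices. Hence
\begin{equation}\label{count}
\sum_\Gamma g(\Gamma)>\sum_Vq(V).
\end{equation}

Choose a holomorphic $1$-form on the normalization of each $\Gamma$, and give it opposite signs on the two sides of $\Gamma$. We may assume that the curves $\Gamma$ are smooth and disjoint on each $\widetilde V$. The chosen forms are the residues of a $2$-form on $\widetilde V$, with simple poles along these curves only, if and only if a class in $H^1(\widetilde V,\omega_{\widetilde V})$ vanishes. This imposes at most $q(V)$ linear conditions. On $S'$ there is no condition, by Grauert--Riemenschneider vanishing.

By \eqref{count} there is a nonzero solution. The resulting $2$-forms, extended by zero on the other components, glue to a section of $\omega_{X_0}$ outside a finite set. This section extends over $X_0$, because $X_0$ is Cohen--Macaulay. This contradicts \eqref{noforms}. So $D'$ lies on no compact component.

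\medskip
\emph{The section.} Write $K_{\mathcal X}=\pi^*K_{\mathcal S}-Z$, with $Z$ exceptional. By the negativity lemma \cite[Lemma 3.39]{KM}, $Z$ is effective, and its support either contains $\pi^{-1}(0)$ or is disjoint from it. In the second case $\mathcal Q=0$, which is impossible because $p_g(S_0,0)>0$. So $D'$ lies on a component $Z_1$ of $Z$. By what we have just proved, $Z_1$ dominates the base. It is therefore contracted to a section $p(t)$ of singular points. These points are not canonical, so, being Gorenstein, they are not rational.

Translate so that $p(t)=0$. At the general point of $D'$, both $\mathcal X$ and $X_0$ are smooth. If $e$ is a local equation of $Z_1$ there, then $(x,y,z)=e\cdot(x',y',z')$ with $x',y',z'$ regular. Since $D$ is a reduced component of the tangent cone, one of $x,y,z$ vanishes to order exactly one along $D'$ on $S'$. Hence one of $x',y',z'$ is a unit.

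So $(x':y':z')$ is a morphism to $\PP^2$ near the general point of $D'$. It maps $D'$ dominantly to $D$. For $t\neq0$, it maps the fiber of $Z_1$ into the projectivized tangent cone of $S_t$ at $p(t)$. The limit of these cones therefore contains $D$.
\end{proof}

\end{document}
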